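\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\CFK}{CFK}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\psl}{\mathfrak{psl}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\wt}{\widetilde}

\title[Gluing along punctured spheres]{Gluing along punctured spheres for the full knot Floer complex}
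\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a gluing theorem for the full knot and link Floer complexes, with no variable set to zero, along a sphere with any number of punctures. A tangle gives a matrix factorization on an explicit toric Calabi--Yau variety, and the Floer complex of a union of two tangles is the derived Hom between their factorizations. Inserting full twists amounts to tensoring with line bundles. This gives a categorified counterpart of the genus zero state spaces of the non-semisimple $\psl(1|1)$ TQFT.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{Man23a}, Manion proved a graded gluing theorem for the decategorified bordered sutured invariants of surfaces. He compared these invariants with the state spaces of punctured surfaces in the $\psl(1|1)$ theories of Mikhaylov \cite{Mik15} and Geer--Young \cite{GY22}. A longer-term aim is explained in \cite{Man23b}. The $\psl(1|1)$ theories are meant to compute torsion, which is categorified by the minus versions of Heegaard Floer theory, whereas the surface gluing of \cite{MR20,SZ26} belongs to the hat version. One would like categories that lift the $\psl(1|1)$ state spaces and over which minus complexes can be glued.

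For a punctured sphere, this asks for a way to recover the full knot Floer complex over $\F[U,V]$ from invariants of two tangles. (Throughout, $\F=\F_2$.) The published gluing theorems known to us lose part of this complex. Ozsv\'ath and Szab\'o \cite{OS19} recover its quotient by $UV$, and their pong algebra \cite{OS22} is a step toward removing that relation. Petkova and V\'ertesi \cite{PV16} block one of the two kinds of basepoint. For four-ended tangles Zibrowius \cite{Zib20} defines a minus invariant, but his gluing theorem computes $\widehat{\mathrm{HFL}}$.

Here we recover the whole complex, for any number of ends, using commutative algebra. Consider tangles with $m=2n$ ends $u_1,\ldots,u_m$, placed in order along the equator of the boundary sphere. Put $d=n-1$ and
\[
S=\F[x_{ji} : 0\le j\le d,\ 1\le i\le m],\qquad U_i=\prod_j x_{ji},\qquad w_j=\prod_i x_{ji},\qquad W=\sum_j w_j .
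\]
We use the following objects.
\begin{itemize}
\item The \emph{weight} of a monomial is the class of its exponent matrix modulo integer matrices of the form $(r_j+s_i)$. The weight zero subring is $S_0=\F[U_i,w_j]/(\prod U_i-\prod w_j)$.
\item For $1=k_0\le k_1\le\cdots\le k_d\le k_{n}=m$, invert every $x_{ji}$ outside the staircase $\{k_j\le i\le k_{j+1}\}$ and take the weight zero part. This is the coordinate ring of an affine space $X_k$, with one coordinate for each entry of the staircase. The $X_k$ glue to a toric variety $X$, the crepant resolution of $\Spec S_0$ given by the staircase triangulation of a product of two simplices.
\item For $a\in\Z_{\ge0}^{m-1}$ put $A_i=a_1+\cdots+a_{i-1}$. Let $\Oc(a)$ be the line bundle on $X$ whose local sections have the weight of the matrix $(-jA_i)$. Let $\tau^a$ add $a_k$ right-handed full twists to the first $k$ ends of a tangle, for each $k$.
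\item Given a Heegaard diagram for a tangle $T$, draw $d$ parallel $\alpha$-circles along the equator. They split each $u_i$ into basepoints $x_{0i},\ldots,x_{di}$. The Floer complex $G(T)$ of the resulting closed diagram is free of finite rank and is graded by weights, so it defines a sheaf on $X$. It satisfies $\partial^2=W+\omega_T$, where $\omega_T$ is the sum of $U_iU_{i'}$ over the strands of $T$ joining two ends $u_i,u_{i'}$.
\end{itemize}
Each closed component contributes two further variables, which we treat as scalars. Let $P$ be the polynomial ring in these variables and the $U_i$. Write $\overline T$ for the mirror of $T$, and $\CF$ for the link Floer complex over $P$, with an independent variable at every basepoint.

\begin{theorem}\label{thm:main}
Let $T$ and $T'$ be tangles with $m=2n$ ends in integer homology balls or, more generally, marked tangles of type $(m,n)$ as in Definition~\ref{def:marked}. For every $a\in\Z_{\ge0}^{m-1}$ there is a homotopy equivalence over $P$,
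\[
\CF(\overline T\cup\tau^aT')\;\simeq\;R\Gamma\big(X,\ \sHom(G(T),G(T'))\otimes\Oc(a)\big),
\]
preserving the relative Maslov and Alexander gradings.
\end{theorem}

The right side is an explicit \v Cech complex of free $P$-modules (Lemma~\ref{lem:cech}). The case $a=0$ is the gluing theorem proper. It has the following consequences.

\begin{corollary}\label{cor:glue}
\leavevmode
\begin{enumerate}
\item Suppose $K=\overline T\cup T'$ is a knot. Setting the $U_i$ alternately equal to $U$ and $V$ along $K$ turns $R\Gamma(X,\sHom(G(T),G(T')))$ into a sum of $2^{n-1}$ shifted copies of $\CFK_{\F[U,V]}(K)$, up to homotopy.
\item A marked tangle $T$ in $S^2\times[0,1]$ has an invariant $G(T)$ over the rings of both ends, and $G(T\circ T')\simeq R\Gamma(X,G(T)\otimes G(T'))$ as relatively graded objects over the ring of the outer end.
\item For $n=2$, the complex $\CF(\overline T\cup T')$ is homotopy equivalent to the weight zero part of $\Hom_S(G(T),G(T'))$.
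\end{enumerate}
\end{corollary}

For four ends, $G(T)$ is Zibrowius's minus invariant up to conventions, so (3) supplies its gluing theorem. The line bundles in Theorem~\ref{thm:main} let us treat a whole family of links at once.

\begin{corollary}\label{cor:twist}
For tangles $T,T'$, the series $\sum_{a\ge0}\dim\widehat{\mathrm{HFL}}(\overline T\cup\tau^aT')\,z^a$ is a rational function of $z_1,\ldots,z_{m-1}$.
\end{corollary}

\begin{example}\label{ex:conifold}
Let $T=T'$ be the crossingless tangle joining $u_2$ to $u_3$ and $u_4$ to $u_1$. Write $p_i=x_{0i}$ and $q_i=x_{1i}$. Then $G(T)$ has two generators, with arrows $p_2p_3+q_4q_1$ and $p_4p_1+q_2q_3$ between them. Its endomorphism sheaf is the Koszul complex of these two functions. They cut out in $X$ the blow-up of the conifold $\{U_1U_4=U_2U_3\}$ along the ideal $(U_1,U_3)$. Taking $a=(0,k,0)$, we find that the minus homology of the torus link $T(2,2k)$ is the ideal $(U_1,U_3)^k$ of $P/(U_1U_4+U_2U_3)$.
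\end{example}

\noindent\textbf{Comparing with 3d non-semisimple TQFT.} In \cite{Mik15,GY22}, a sphere with $m$ generically labeled punctures has a state space of graded dimension $(t^{1/2}-t^{-1/2})^{m-2}$, up to a signed power of $t$. The origin of $X_k$ is a critical point of $W$ exactly when every row of the staircase has at least two entries, that is, when $1<k_1<\cdots<k_d<m$. There are $\binom{m-2}{d}$ such points, one for each basis vector of the $d$th graded piece of the state space. Ordinary tangles use the middle piece, and marked tangles allow every $0\le d\le m-2$. We claim only this numerical comparison and do not compute Grothendieck groups. We also do not treat signs or surfaces of positive genus.

\begin{remark}
Several ideas used below come from earlier work. The equatorial circle with split basepoints is due to Zibrowius \cite{Zib20}, and Floer complexes with one variable per suture are due to Alishahi--Eftekhary \cite{AE15}. Auroux \cite{Aur10} related bordered Floer theory to Fukaya categories of symmetric products. Toric Landau--Ginzburg mirrors of this kind appear in \cite{AAK16}; Lekili--Polishchuk \cite{LP20} proved mirror symmetry for wrapped Fukaya categories of symmetric products of punctured spheres. See also \cite{ALR23} for a related approach to $\mathfrak{gl}(1|1)$ link homology. Our comparison map is modeled on family Floer theory \cite{Abo17}, and our winding argument on the large surgery theorem of \cite{OS04}.
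\end{remark}

\noindent\textbf{Organization.} Section~\ref{sec:prelim} defines $G(T)$ and the \v Cech complex. Sections~\ref{sec:wound} and~\ref{sec:map} construct a map from a highly wound Heegaard diagram to that complex. The main gluing lemma, in Section~\ref{sec:lemma}, shows that the map is an equivalence in a range of degrees which grows with the winding. We deduce the theorem in Section~\ref{sec:proof} and the corollaries in Section~\ref{sec:cors}. Two degree estimates are postponed to Section~\ref{sec:degree}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Marked graphs and their Floer complexes}

\begin{definition}\label{def:marked}
A \emph{marked graph} is a finite bipartite graph embedded in an integer homology sphere, with vertices of types $\alpha$ and $\beta$. Each edge has a rational \emph{mass} in $(0,2)$, and the masses at each vertex sum to $2$. A \emph{marked tangle of type $(m,n)$} is the same data in a homology ball, with $m$ further edges of mass $2n/m$ joining $\beta$-vertices to the boundary points $u_1,\ldots,u_m$.
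\end{definition}

A marked tangle has $n$ more $\beta$-vertices than $\alpha$-vertices. An ordinary tangle is marked by placing a $\beta$-vertex on each strand and one vertex of each type on each closed component, with all masses $1$. Passing to $\overline T$ reverses the orientation of the ball and exchanges the two types, so $\overline T\cup T'$ is a marked graph.

A Heegaard diagram for a marked graph $\Gamma$ has one basepoint for each edge. The complement of the $\alpha$-curves has one planar component, or \emph{$\alpha$-region}, for each $\alpha$-vertex, and likewise for $\beta$. The module $\CF(\Gamma)$ is free over the polynomial ring on the edges, and $\partial$ records the multiplicities of holomorphic disks at all basepoints. Let $\omega_\Gamma$ be the sum, over all vertices, of the product of the incident variables. Define $\omega_T$ in the same way.

A module with an odd operator whose square is a scalar is a \emph{factorization}; we use the language of chain complexes for these. Our factorizations are relatively graded by the group generated by the degrees of the variables and of $\partial$, subject to the condition that each vertex monomial has the degree of $\partial^2$. This includes all Maslov and Alexander gradings, and all maps below are homogeneous for it. By \emph{degree} we mean the specialization in which $\partial$ has degree $-1$ and a variable has degree minus its mass.

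We use the following standard results.
\begin{itemize}
\item[(H1)] On $\CF(\Gamma)$ we have $\partial^2=\omega_\Gamma$, and Heegaard moves induce homotopy equivalences \cite[Theorems 4.7 and 5.5]{OS08}, \cite{Juh06,AE15}, \cite[Lemma 2.1]{Zem17}.
\item[(H2)] Enlarge a diagram by two small translates of one curve, one in each attaching set, meeting in points $\theta^\pm$. Suppose the curve is either the meridian of a new torus summand or a small circle around new basepoints. For a long neck, the generators $\x\times\theta^+$ span a subcomplex. This subcomplex and the quotient, spanned by the $\x\times\theta^-$, are both copies of the original complex \cite[Proposition 6.5]{OS08}, \cite{Zem15}.
\item[(H3)] In a grid diagram, the positive domains of index one are the empty rectangles, and each counts once \cite{MOS09}.
\item[(H4)] A domain $\phi$ from $\x$ to $\y$ has index $e(\phi)+n_\x(\phi)+n_\y(\phi)$ \cite{Lip06}.
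\end{itemize}
Some of these sources have fewer basepoints in each region or impose relations on the variables. Their curve counts are made one homotopy class at a time, so they also hold with our coefficients.

Write $\widehat C$ for the complex obtained from a free factorization $C$ by setting all variables of the coefficient ring to zero. We use the following form of Nakayama's lemma.
\begin{itemize}
\item[(N)] Suppose the variables have nonpositive degree, and all have negative degree in some specialization of the grading. If $C$ has finitely many generators above any given degree, then canceling the unit entries of $\partial$ gives a homotopy equivalent free factorization whose generators form a basis of $H(\widehat C)$.
\end{itemize}
In particular, the maps in (H1) are homotopy equivalences because they induce isomorphisms on sutured Floer homology.

\subsection{The factorization of a tangle}\label{sec:G}

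Divide the sphere into a left cap, a right cap and a \emph{band} between them, with coordinates $(h,\theta)$, where $\theta\in\R/\Z$. We call $h$ the height, and place $u_i$ at $\theta=i/m$. Start from a sutured Heegaard diagram for the exterior of a marked tangle $T$. After handleslides and finger moves it has the following form.
\begin{itemize}
\item The surface is the sphere with handles attached inside a small disk $D$ in the left cap.
\item The curves $\alpha$ lie over $D$. They consist of a meridian of each handle and the boundaries of disjoint \emph{$\alpha$-disks}, one for each $\alpha$-vertex. These disks contain all basepoints other than the $u_i$.
\item There are $d$ more curves in $\beta$ than in $\alpha$. They meet the band in arcs $\theta=\mathrm{const}$, called \emph{segments}, which cut it into \emph{gaps}.
\item Every $\beta$-curve meets the band and meets every $\alpha$-curve.
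\end{itemize}

Add level circles $\ell_1,\ldots,\ell_d$, in order of height, to $\alpha$. They cut the sphere into \emph{rows} $0,\ldots,d$; rows $1,\ldots,d-1$ are the \emph{middle rows}. Replace $u_i$ by one basepoint $x_{ji}$ of mass $2/m$ in each row, in the same gap. Define $G(T)$ to be the Floer complex of this diagram. By (H1), $\partial^2=W+\omega_T$.

For a generator $\x$, let $\theta_l\in\R$ lift the coordinate of its point on $\ell_l$. Give $\x$ the weight of the matrix
\begin{equation}\label{eq:weight}
\pm\sum_{l\le j}\lfloor i/m-\theta_l\rfloor .
\end{equation}
The multiplicity of a domain jumps across $\ell_j$ by the coefficient of its boundary on $\ell_j$. So for one choice of sign, fixed by the orientation conventions, $\partial$ preserves weights. The same reasoning applies to the maps for Heegaard moves, so $G(T)$ with its weights is an invariant of $T$ up to homotopy equivalence. Localizing and taking weight zero makes it a factorization on $X$ whose underlying sheaf is a sum of line bundles.

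\begin{lemma}\label{lem:contractible}
Consider a chart $X_k$ and a middle row $j$. Suppose the $u_i$ with $k_j\le i\le k_{j+1}$ lie in one gap, and the $\beta$-region containing them has some further basepoint. Then $G(T)$ is contractible near every point of $X_k$ over the origin of $\Spec P$.
\end{lemma}

\begin{proof}
The differential depends on these variables $x_{ji}$ only through their product $\xi$. Differentiating $\partial^2=W+\omega_T$ with respect to $\xi$ shows that $w_j/\xi+B/\xi$ is null-homotopic, where $B$ is the monomial of the $\beta$-region. The first term is invertible on $X_k$, and the second is divisible by a variable of $P$.
\end{proof}

\subsection{The \v Cech complex}

Put $\Hc=\sHom(G(T),G(T'))\otimes\Oc(a)$, and now let $P$ be the polynomial ring on the edges of $\overline T\cup T'$. On $\Hc$ we have $\partial^2=\omega_T+\omega_{T'}\in P$.

We use the standard derived category of graded factorizations; see \cite{EP15}. Over a polynomial ring it is the homotopy category of free factorizations. The functor $R\Gamma$ is computed by totalizing any bounded acyclic resolution. It satisfies Mayer--Vietoris and base change, and it vanishes on locally contractible objects. Proper pushforward preserves coherence.

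The variety $X$ is flat over $P$ and proper over $P[w_0,\ldots,w_d]$. Hence $R\Gamma(X,\Hc)$ has a finite free model over the latter ring. Since $\deg w_j=-2$, this model has finitely many generators over $P$ above any given degree, so (N) applies to it.

Let $X^\circ$ be the union of the charts with $k_1<\cdots<k_d$. A \emph{cube} is a product $Q=Q_1\times\cdots\times Q_d$, where each $Q_j\subset[1,m]$ is an integer or an interval $[k,k+1]$, and $\max Q_j<\min Q_{j+1}$. Let $X_Q$ be the intersection of the charts at the vertices of $Q$.

\begin{lemma}\label{lem:cech}
We have $R\Gamma(X,\Hc)\simeq R\Gamma(X^\circ,\Hc)\simeq\check C(\Hc)$, where
\[
\check C(\Hc)=\bigoplus_Q\Gamma(X_Q,\Hc).
\]
The summand $Q$ has its degree lowered by $\dim Q$. The differential is that of $\Hc$ plus the restrictions to cubes of one higher dimension.
\end{lemma}

\begin{proof}
The points of $X\setminus X^\circ$ near which $\Hc$ is not contractible form a closed set. It is invariant under the scaling action given by the degree. By properness, if it is nonempty it has a point over the origin of $\Spec P$. That point lies in a chart with $k_j=k_{j+1}$ for some middle row $j$, contrary to Lemma~\ref{lem:contractible}. Mayer--Vietoris now gives the first equivalence.

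A point lies in $X_k$ exactly when $k_j\le i\le k_{j+1}$ for each $x_{ji}$ vanishing there. Thus the cubes $Q$ with $X_Q$ containing a given point of $X^\circ$ are the cubes inside a fixed box. Their union is contractible: slide the first coordinate down to its least value, then the second, and so on. The cubical complex of sheaves is therefore a resolution, and the $X_Q$ are affine.
\end{proof}

\section{A gluing theorem for the full complex}

\subsection{The wound diagram}\label{sec:wound}

Choose diagrams $(\alpha,\beta)$ and $(\alpha',\beta')$ for $T$ and $T'$ as in Section~\ref{sec:G}. Draw them on one sphere, with disjoint disks $D$ and $D'$, so that $D$ misses $\beta'$ and $D'$ misses $\beta$. Place every segment at a generic angle within $1/(10m)$ of one of the angles $(i+\frac12)/m$.

Fix a large integer $N$, and let the band be $|h|\le N+1$. Replace each segment $\theta=\theta_0$ of $\beta'$ by the line $\theta=\theta_0+\kappa h$, where $\kappa=\pm1$ is chosen below. Put $u_i$ at height $A_i+i/(mL)$, where $L$ is a large integer. Twisting along the boundary of a cap does not change a tangle, while the winding between $u_k$ and $u_{k+1}$ adds $a_k$ full twists.

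For heights $t=(t_1<\cdots<t_d)$ in $[-N,N]$, let $\ell_t$ be the corresponding level circles. Consider the triple
\[
\gamma_0(t)=\ell_t\cup\alpha\cup\alpha',\qquad \gamma_1=\beta\cup\alpha',\qquad\gamma_2=\alpha\cup\beta'.
\]
Repeated curves are small translates meeting in two points, and the bigons between them are called \emph{thin}. The complex $C_N=\CF(\gamma_1,\gamma_2)$ is the left side of Theorem~\ref{thm:main}. Each of its generators has exactly $d$ points in $\beta\cap\beta'$. Call a generator \emph{inner} if these all lie in $|h|<N$. Inner generators exist by the last condition in Section~\ref{sec:G}.

A \emph{strand} $s$ is a pair consisting of a segment of $\beta$ and a segment of $\beta'$, lifted to lines in the $(h,\theta)$-plane, up to simultaneous deck translation. The lines cross at a height $h(s)$. Together with a level line they bound a triangle, which we call a \emph{wedge}. Choose $\kappa$ so that wedges are positive domains for the triangle map
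\[
\CF(\gamma_0,\gamma_1)\otimes\CF(\gamma_1,\gamma_2)\to\CF(\gamma_0,\gamma_2).
\]
This fixes the handedness of $\tau$, independently of $T$ and $T'$. The case $k=1$ of Example~\ref{ex:conifold} gives the positive Hopf link, which identifies the twists as right-handed.

\begin{lemma}\label{lem:admissible}
For every $t$, a nonzero periodic domain of the triple with nonnegative multiplicities has positive index.
\end{lemma}

\begin{proof}
Both tangles lie in homology balls. So a periodic domain is a combination of regions of the three attaching sets, which have index $2$, and of differences of thin bigons, which have index $0$.

On any level circle we can find $m$ points which lie in the $\beta$-gaps of $u_1,\ldots,u_m$ and, after a cyclic shift, in their $\beta'$-gaps. Choose such points in each row and give them mass $2/m$. Together with the basepoints over $D$ and $D'$, they give every region mass $2$. The index of a periodic domain is therefore the sum of its multiplicities at these points, counted with mass.

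Suppose the domain is nonnegative and its index is not positive. Then all these multiplicities vanish. Every cyclic shift occurs in the collar $-N-1\le h\le -N$, which lies in row $0$. Hence the $\beta$-regions containing the $u_i$ have equal coefficients, and so do the $\beta'$-regions containing them. We may normalize these coefficients to be $0$, and then all rows have coefficient $0$.

Every $\beta$-region meets the $\beta'$-gap of $u_1$ in the collar, so its coefficient is nonnegative. Every $\alpha$-disk meets the $\beta$-region of $u_1$. Comparing the multiplicity there with the multiplicity $0$ at a basepoint of the disk shows that the $\beta$-region of that basepoint has nonpositive coefficient. So all $\beta$-regions have coefficient $0$. The same follows for the $\beta'$-regions, and then for the disks. A nonzero combination of differences of thin bigons has both signs, so the domain is zero.
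\end{proof}

Next we add basepoints of mass zero, whose variables will later be set to $1$. The heights of the points of $\beta\cap\beta'$ in the band are distinct and are not integers. Take $L$ so large that they are more than $4/L$ apart and more than $4/L$ from the integers. The \emph{spiral} is the curve $\theta=Lh$, $|h|\le N$. It passes through all the $u_i$, and by genericity it misses $\beta\cap\beta'$. For large $L$ it meets every parallelogram cut out by $\beta\cup\beta'$ in $|h|\le N$. A crossing of the spiral with a segment is an \emph{event}.
\begin{itemize}
\item Choose \emph{punctures} $z_1,\ldots,z_M$ in order along the spiral, including the $u_i$. We require at least two on each component of the spiral minus the events. We also require one at a height very slightly greater than that of each point of $\beta\cap\beta'$ in $|h|<N$.
\item Put a \emph{cap basepoint} in each component of $\{|h|>N\}$ minus the curves, except in the thin bigons.
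\end{itemize}
Now every elementary domain of $(\gamma_1,\gamma_2)$ contains a basepoint.

Repeat Section~\ref{sec:prelim} with $M$ columns and with the cap basepoints, obtaining $\wt P$, $\wt X$, $\wt\Hc$ and $\wt C_N$. In \eqref{eq:weight}, the quantity $i/m-\theta_l$ is replaced by the $\theta$-distance from the lifted segment to a fixed lift of $z_i$, measured at the height of $z_i$. For $T'$ this shifts the column of $u_i$ by a multiple of $A_i$, which accounts for $\Oc(a)$. Setting the new variables to $1$ thus recovers $X$, $\Hc$ and $C_N$.

The masses can be perturbed so that every basepoint has positive mass while the regions of $\gamma_1$ and $\gamma_2$ keep mass $2$. Indeed, by Farkas's lemma the only obstruction is a nonzero nonnegative periodic domain of index $0$, which Lemma~\ref{lem:admissible} excludes. A small perturbation gives a second grading in which the $w_j$ and all variables of $\wt P$ have negative degree. Using it for the scaling action, Lemma~\ref{lem:cech} and (N) remain valid. The last hypothesis of Lemma~\ref{lem:contractible} is now automatic, because of the cap basepoints.

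For a strand $s$, let $c_k(s)$ count the lifts of $z_k$ between its two lines, with a plus sign if $h(z_k)>h(s)$ and a minus sign otherwise. Then
\begin{equation}\label{eq:c}
|c_k(s)-(h(z_k)-h(s))|<1 .
\end{equation}
By \eqref{eq:weight}, the $\wt P$-module $\Gamma(\wt X_Q,\wt\Hc)$ has a basis of symbols $[\x,\x',s_1,\ldots,s_d]_Q$. Here $\x$ and $\x'$ are generators of $G(T)$ and $G(T')$, and $s_j$ is a strand on the two segments that they use on $\ell_j$. The symbol sends $\x$ to $\prod x_{jk}^{n_{jk}}\x'$, where
\begin{equation}\label{eq:n}
n_{j-1,k}-n_{jk}=c_k(s_j)
\end{equation}
and, in each column, the least exponent of a non-inverted variable is $0$.

\subsection{The gluing map}\label{sec:map}

Identify the integer $k$ with the height of $z_k$, so that the cubes parametrize positions $t$ of the circles. For $t$ in the interior of $Q$, the non-inverted variables of column $k$ are those of the rows touching $z_k$. There are two if a circle passes through $z_k$, and one otherwise.

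Sliding along the segments of $\beta$ identifies all the diagrams $(\gamma_0(t),\gamma_1)$. Use these diffeomorphisms to transport one regular almost complex structure with long necks, and do the same for $(\gamma_0(t),\gamma_2)$. By (H2), $G(T)$ is the subcomplex of $\CF(\gamma_0,\gamma_1)$ with $\theta^+$ on all repeated curves. Likewise $G(T')$ is the quotient of $\CF(\gamma_0,\gamma_2)$ with $\theta^-$ on all repeated curves.

Extend these data, and a fixed structure for $(\gamma_1,\gamma_2)$, to a generic family for holomorphic triangles over the cubes, by induction on dimension. We use the cylindrical formulation \cite{Lip06}, in which holomorphic curves have nonnegative multiplicities.

A class $\psi$ of triangles can be transported as $t$ varies. Let $n_{jk}(\psi)$ be its multiplicity at $z_k$ when the circles are moved so that $z_k$ lies in row $j$. These numbers satisfy \eqref{eq:n}, where $s_j$ is the strand determined by the boundary of $\psi$ on $\ell_j$. Let $\mathrm{mon}(\psi)$ be the product of $\prod x_{jk}^{n_{jk}(\psi)}$ with the usual monomial for the other basepoints. Define $\nu\colon\wt C_N\to\check C(\wt\Hc)$ by
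\[
\nu(\y)_Q(\x)=\sum_{\x'}\ \sum_{\substack{\psi\in\pi_2(\x,\y,\x')\\ \mu(\psi)=-\dim Q}}\#\mathcal M_Q(\psi)\,\mathrm{mon}(\psi)\,\x',
\]
where $\mathcal M_Q(\psi)$ is the moduli space parametrized by $t\in Q$.

\begin{lemma}
The map $\nu$ is a homogeneous chain map.
\end{lemma}

\begin{proof}
The sums are finite by Lemma~\ref{lem:admissible}. Only inverted variables can have negative exponents, so $\nu(\y)_Q$ is regular on $\wt X_Q$. Homogeneity follows from the description of periodic domains in the proof of that lemma.

Consider the ends of $\mathcal M_Q(\psi)$ for $\mu(\psi)=1-\dim Q$. Boundary degenerations and closed components have index at least $2$, so they do not occur. The strip equations are regular and, up to diffeomorphism, independent of $t$. Hence an end is either a point over a facet of $Q$ or the breaking of an index one strip at one of the three corners. The former give the \v Cech differential, and the latter give the three Floer differentials.
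\end{proof}

Fix the degrees on $G(T)$ and $G(T')$, and shift those on $C_N$ so that $\nu$ has degree $0$.

\subsection{The main gluing lemma}\label{sec:lemma}

\begin{lemma}\label{lem:main}
There is a constant $C$, independent of $N$, with the following property. After all variables of $\wt P$ are set to zero, $\nu$ induces an isomorphism on homology in degrees greater than $C-2N$.
\end{lemma}

\begin{proof}
The differential of the source is now zero. In $G(T)$ and $G(T')$ only domains in the middle rows survive. By (H3) these are empty rectangles, which exchange the segments used by two circles. The target therefore splits according to the points of $\x,\x'$ in the caps and the two sets of $d$ segments they use. In Steps 1--3 we fix one summand.

\smallskip
\noindent\textbf{Step 1: passing to components.}
Let $E=E_0\cup\cdots\cup E_M$ be a nodal chain, where $E_0,E_M$ are affine lines and the other components are projective lines. Its nodes are $o_k=E_{k-1}\cap E_k$. It is covered by charts $\Spec\F[p_k,q_k]/(p_kq_k)$ centered at the nodes, with $q_kp_{k+1}=1$. The fiber of $\wt X^\circ$ over the origin is the union in $E^d$ of the products of charts with $k_1<\cdots<k_d$. The coordinates in the $j$th factor are $p_{k_j}=x_{j-1,k_j}$ and $q_{k_j}=x_{j,k_j}$.

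By \eqref{eq:n}, the line bundle of a pair $(\x,\x')$ is an external product of line bundles on $E$. In the $k$th chart a strand $s$ is the section $p_k^{c_k(s)}$ if $c_k(s)\ge0$, and $q_k^{-c_k(s)}$ otherwise. The degree on a projective line $E_k$ is $c_{k+1}-c_k\in\{-1,0,1\}$, so there is no higher cohomology on any component.

Resolve $\Oc_E$ by $\bigoplus\Oc_{E_k}\to\bigoplus\Oc_{o_k}$ in each factor. The terms are indexed by products $Z_1\times\cdots\times Z_d$ of components and nodes. Call a product \emph{separated} if the $Z_j$ are disjoint and occur in order along $E$. Separated products lie entirely in $\wt X^\circ$, and their terms form a subcomplex.

If any other product meets a chart, then $Z_j\cap Z_{j+1}\ne\varnothing$ for some $j$, and so $k_{j+1}-k_j\le2$. Three consecutive punctures are separated by at most one event. They thus lie in a single gap of $\beta$ or of $\beta'$, and Lemma~\ref{lem:contractible} makes the term acyclic. The target of $\nu$ is therefore quasi-isomorphic to
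\begin{equation}\label{eq:model}
\bigoplus_{\text{separated}}\Gamma(Z_1\times\cdots\times Z_d,\wt\Hc),
\end{equation}
with differential given by rectangles and by restriction to nodes.

\smallskip
\noindent\textbf{Step 2: cutting along the spiral.}
Of the two families of segments, call the one with smaller slope $d\theta/dh$ \emph{closed} and the other \emph{open}. As $k$ increases, $c_k(s)$ rises by one when the spiral crosses the closed segment of $s$. It falls by one when the spiral crosses the open segment.

The spiral cuts the segments into \emph{pieces}. The \emph{window} of a piece is its interval of heights, taken closed or open according to its family. Give the height axis a cell structure whose $0$-cells stand for the $E_k$ and whose $1$-cells stand for the $o_k$. We place $E_k$ between $h(z_k)$ and $h(z_{k+1})$, at the event if there is one.

Fix one segment from each family. The line bundle has one section on each node. On a projective line it has two sections at an event of the closed segment, each vanishing at one node. It has none at an event of the open segment, and one otherwise. Its sections therefore correspond to choices of a piece of each segment and a cell contained in both windows. Restriction to nodes is the cellular coboundary.

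Suppose all $Z_j$ are nodes. A rectangle then survives exactly when it contains no puncture, or equivalently when it misses the spiral. In that case its two sides along segments lie in single pieces, and it exchanges the circles using these pieces. Sections on projective lines of degree at most one are determined by their values at the nodes. So this also determines the rectangle maps on the other products of compact components.

In particular, the differential preserves the set of $2d$ pieces in use. Call a piece \emph{interior} if both its ends lie on the spiral. The generators of \eqref{eq:model} involving $E_0$, $E_M$ or a non-interior piece span a direct summand. By Lemma~\ref{lem:degree1} below, this summand lies in degrees at most $C-2N$.

It remains to consider a choice of $2d$ interior pieces. Cutting the band along the spiral gives a strip, and the pieces are arcs across it. Let $I_1,\ldots,I_d$ be the closed windows and $J_1,\ldots,J_d$ the open ones, in their order along the strip. In each family both the left and the right endpoints increase. A level circle meets the pieces of a family in the same order as $\theta$ increases. On $\Delta=\{t_1<\cdots<t_d\}\subset\R^d$ consider the sheaves
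\[
\Ac=\bigoplus_{\sigma\in S_d}\F_{\{t\,:\,t_j\in I_{\sigma(j)}\ \forall j\}},\qquad
\Bc=\bigoplus_{\sigma\in S_d}\F_{\{t\,:\,t_j\in J_{\sigma(j)}\ \forall j\}}.
\]
The displayed sets shrink as $\sigma$ increases in the Bruhat order. Give $\Ac$ the differential which sums the restriction maps along Bruhat covers. Give $\Bc$ the differential which sums the extensions by zero in the opposite direction.

Empty rectangles in the strip are exactly Bruhat covers. By \eqref{eq:n}, a rectangle between circles $j<j'$ lowers $c(s_j)$ over its range of angles. So it moves the closed end of $s_j$ to larger $\theta$, or its open end to smaller $\theta$. These are the directions just chosen. Our summand is thus the complex of compactly supported cellular cochains of $\Ac\otimes\Bc$ on the open set $\Omega\subset\Delta$ formed by the separated cells.

We need the following observation.
\begin{itemize}
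\item[($*$)] If $t_j$ and $t_{j+1}$ lie in exactly the same windows $I_l$, then the stalk $\Ac_t$ is acyclic. The same holds for the $J_l$ and $\Bc_t$.
\end{itemize}
Indeed, the permutations occurring in the stalk come in pairs $\{\sigma,\sigma\circ(j\ \,j{+}1)\}$. Filtering by the length of the shorter member leaves only the isomorphism within each pair.

At a point of $\Delta\setminus\Omega$, some interval $[t_j,t_{j+1}]$ contains at most one event, so ($*$) applies to one of the families. Our summand therefore computes $R\Gamma_c(\Delta,\Ac\otimes\Bc)$.

\smallskip
\noindent\textbf{Step 3: shrinking the windows.}
Remove a half-open interval $K=(e',e]$ from the right end of some $I_l$, keeping the order of the right endpoints. Suppose that every open window either contains $K$ or misses it. We claim that $R\Gamma_c$ does not change.

The kernel $\Ac'$ of the restriction map on $\Ac$ consists of the terms in which the circle using $I_l$ lies in $K$. Stratify $\Delta$ by which $t_j$ lie before, in and after $K$.
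\begin{itemize}
\item If no $t_j$ lies in $K$, then $\Ac'=0$.
\item If two or more do, then $\Bc$ is acyclic by ($*$).
\item If exactly one does, then $\Ac'\otimes\Bc$ is pulled back along the projection forgetting that coordinate. The fiber is $K$, and $R\Gamma_c(K,\F)=0$.
\end{itemize}
This proves the claim. By the same argument we may remove $[e',e)$ from the right end of some $J_l$, provided every closed window contains or misses it.

Consequently a right endpoint can be moved to the left past any left endpoint of another window, by stopping at that endpoint and then continuing. We only have to preserve the order of the $2d$ right endpoints.

The orders of the left and right endpoints agree, except that two pieces which cross are transposed. Such a pair is adjacent in both orders, since the heights of crossings are more than $4/L$ apart. Work from left to right. If a piece crosses no other, move its right endpoint to just after its left endpoint. If two pieces cross, move both right endpoints to just after the later left endpoint.

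The windows are now disjoint, except for crossing pairs. In a crossing pair the piece of smaller slope starts later and ends earlier, so its closed window lies inside the open one. Hence $\Ac\otimes\Bc$ is zero unless the pieces form $d$ crossing pairs. In that case it is the constant sheaf on a product of $d$ closed intervals, and $R\Gamma_c$ is $\F$ in cochain degree $0$.

A choice of $d$ crossing pairs, together with the fixed points in the caps, is exactly an inner generator $\y$. Its homology class has the degree of $[\x,\x',s_1,\ldots,s_d]_{t(\y)}$. Here the $s_j$ are the strands crossing at the points of $\y$, in order of height, and $t(\y)$ is the vertex given by the punctures just beyond these heights.

\smallskip
\noindent\textbf{Step 4: small triangles.}
For an inner $\y$, let $\psi_\y$ be the class at $t(\y)$ made of the $d$ small wedges at its points in the band and of the usual small triangles in the thin bigons. It has index $0$, contains no basepoint, and has one holomorphic representative. In particular, the class found in Step 3 has degree $\deg\y$.

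Let $\varepsilon_\y$ be the coefficient of the basis element $[\x,\x',s_1,\ldots,s_d]_{t(\y)}$. It vanishes on boundaries. Indeed, the \v Cech differential does not land on vertices, and at $t(\y)$ every middle row contains a full turn of the spiral, so no rectangle survives.

Suppose $\psi$ contributes to $\varepsilon_\y(\nu(\y'))$. Then $\psi$ has the same boundary on the circles as $\psi_\y$ and avoids all basepoints. Modulo differences of thin bigons, $\psi-\psi_\y$ is a domain of $(\gamma_1,\gamma_2)$ from $\y'$ to $\y$ which avoids all basepoints. Such a domain is zero. Hence $\y'=\y$, and positivity forces $\psi=\psi_\y$. We conclude that $\varepsilon_\y(\nu(\y'))=\delta_{\y\y'}$, so the inner generators map to independent homology classes.

By Lemma~\ref{lem:degree2} below, all generators of the source in degrees greater than $C-2N$ are inner. By Steps 2 and 3, the homology of the target has the same finite dimension as the source in each of these degrees. The lemma follows.
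\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:main} and (N), the cone of $\nu$ is homotopy equivalent to a free factorization over $\wt P$ with all generators in degrees at most $C+1-2N$. The new variables have degree zero. Setting them to $1$ and using base change gives a map
\[
\nu_N\colon C_N\to R\Gamma(X,\Hc)
\]
over $P$ whose cone has the same property.

Next, the graded vector space $H(\widehat C_N)$ does not depend on $N$. The diagrams for $N$ and $N+1$ differ by twisting $\beta'$ along the boundaries of the caps. On the right this is an isotopy. On the left it is a composition of isotopies, handleslides over $\alpha$, and a diffeomorphism twisting along $\partial D'$. Fix an inner generator $\y_0$ whose points in the band have $|h|<1$. These moves do not affect its points, so the induced equivalences preserve degrees measured from $\y_0$. The degree of $\y_0$ itself is independent of $N$ by Step 4.

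Letting $N$ grow, we see that the homology of $R\Gamma(X,\Hc)$ at the origin of $\Spec P$ has the same graded dimension as $H(\widehat C_N)$. Both are therefore supported in a fixed finite set of degrees. For large $N$, the map $\nu_N$ is an isomorphism between them in every degree. By (N), it is then a homotopy equivalence.
\end{proof}

\subsection{Proofs of Corollaries~\ref{cor:glue} and~\ref{cor:twist}}\label{sec:cors}

\begin{proof}[Proof of Corollary~\ref{cor:glue}]
(1) Adding an adjacent pair of basepoints to a knot tensors its complex with a factorization on two generators. The arrows are $U_w+U_{w'}$ and $V_z+V_{z'}$, where $w,z$ are the new basepoints and $w',z'$ are their neighbors \cite[Section 5]{Zem17}. Both arrows vanish under the stated specialization. Apply this $n-1$ times.

(2) Here the outer ends of $T$ are attached to $\beta$-vertices and its inner ends to $\alpha$-vertices. Close the outer end by level circles, as in Section~\ref{sec:G}. The result is $\overline{T_1}$ for a marked tangle $T_1$, whose edges include the variables $x_{ji}$ of the outer end. Define $G(T)$ to be the dual of $G(T_1)$. Since $G(T\circ T')=\CF(\overline{T_1}\cup T')$, Theorem~\ref{thm:main} applies.

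(3) For $d=1$, the part of the \v Cech complex belonging to one symbol $[\x,\x',s]$ is a map $P^m\to P^{m-1}$. The vertex $k$ maps by the identity to the edge on its left if $c_k(s)\ge0$, and to the edge on its right if $c_k(s)\le0$. For $a=0$ the numbers $c_k(s)$ take at most two consecutive values, so they are all nonnegative or all nonpositive. The map is therefore split surjective. Its kernel is spanned by the least monomial of $S$ satisfying \eqref{eq:n}, and these kernels make up the weight zero part of $\Hom_S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:twist}]
Each $\Oc(a)$ is generated by global sections. Indeed, the least monomial with $n_{j-1,i}-n_{ji}=A_i-A_{k_j}$ has exponent zero on the staircase of $X_k$, so it does not vanish there.

Since $X$ is proper over $S_0$, for any coherent sheaf $\mathcal F$ the sum $\bigoplus_aH^*(X,\mathcal F\otimes\Oc(a))$ is a finitely generated module over a $\Z_{\ge0}^{m-1}$-graded polynomial ring over $S_0$. By the \v Cech spectral sequence, the same is true of the sum over $a$ of the homologies of $R\Gamma(X,\Hc)$ at the origin of $\Spec P$. By Theorem~\ref{thm:main}, its graded pieces are the finite-dimensional spaces $\widehat{\mathrm{HFL}}(\overline T\cup\tau^aT')$, tensored with a fixed vector space. Its Hilbert series is therefore rational.
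\end{proof}

\section{Constraints on degree}\label{sec:degree}

We finish with the two estimates used in Lemma~\ref{lem:main}. All implied constants depend on the original diagrams and on $a$, but not on $N$ or on the added basepoints.

\begin{lemma}\label{lem:degree1}
A generator of \eqref{eq:model} involving $E_0$, $E_M$ or a non-interior piece has degree at most $-2N+O(1)$.
\end{lemma}

\begin{proof}
Let $t_l$ be the heights of its circles and $s_l$ its strands. By \eqref{eq:c} we have $h(s_l)=t_l+O(1)$, except that $h(s_l)$ may be smaller on $E_0$ and larger on $E_M$. By hypothesis some $|t_l|$ is at least $N-1$.

Consider the column $k$ of one of the $u_i$, and choose a non-inverted row $r$ with $n_{rk}=0$. By \eqref{eq:c} and \eqref{eq:n},
\[
n_{jk}=\sum_{j<l\le r}|h(s_l)|+O(1)\quad(j\le r),\qquad
n_{jk}=\sum_{r<l\le j}|h(s_l)|+O(1)\quad(j\ge r).
\]
So the entries of this column sum to at least $N-O(1)$. There are $m$ such columns, and their variables have degree $-2/m$. The other columns have degree $0$, and the remaining contributions to the degree are bounded.
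\end{proof}

\begin{lemma}\label{lem:degree2}
A generator $\y$ of $C_N$ which is not inner has degree at most $-2N+O(1)$.
\end{lemma}

\begin{proof}
Let $\y_0$ be as in Section~\ref{sec:proof}. The winding takes place along null-homologous curves, so there is a domain $\phi$ from $\y$ to $\y_0$ whose boundary has bounded coefficients. Normalize it to vanish at $u_1$. Its multiplicity varies by $O(1)$ on each level circle and on each cap.

Let $Y$ be the set of points of $\y$ in $\beta\cap\beta'$ to the left of $h=0$. For $s\in Y$ put $\rho(s)=|h(s)|$, or $\rho(s)=N+1$ if $s$ lies in the cap. For $h<-1$, the net number of times $\partial\phi$ crosses level $h$ along $\beta'$ is the number of points of $Y$ to the left of that level. Each such crossing changes the average multiplicity at unit rate. Since wedges are positive, the multiplicity increases toward $h=0$. At height $h<0$ it is therefore
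\[
-\sum_{s\in Y}\min(|h|,\rho(s))+O(1).
\]
On the left cap it is $-\rho+O(1)$, where $\rho=\sum_{s\in Y}\rho(s)$.

The difference $\deg\y-\deg\y_0$ is the index of $\phi$ minus its multiplicities at the basepoints, counted with mass. We compute the index by (H4). The band is tiled by parallelograms, so it does not contribute to the Euler measure.

Suppose the left cap has $g$ handles and $r$ disks. It has Euler characteristic $1-2g$ and mass $2r$. Each of $\y$ and $\y_0$ has $g+r$ points there on $\alpha\cup\alpha'$. Up to $O(1)$, the left half of the diagram thus contributes
\[
-\rho\big(1-2g+2(g+r)-2r\big)-\sum_{s,s'\in Y}\min(\rho(s),\rho(s'))\ \le\ -2\rho .
\]
The same computation applies to the right half. Since $\y$ is not inner, one of the two halves has $\rho\ge N$.
\end{proof}

\begin{thebibliography}{Man23b}

\bibitem[AAK16]{AAK16} M.~Abouzaid, D.~Auroux and L.~Katzarkov, \emph{Lagrangian fibrations on blowups of toric varieties and mirror symmetry for hypersurfaces}, Publ. Math. IH\'ES 123 (2016).

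\bibitem[Abo17]{Abo17} M.~Abouzaid, \emph{The family Floer functor is faithful}, J. Eur. Math. Soc. 19 (2017).

\bibitem[AE15]{AE15} A.~Alishahi and E.~Eftekhary, \emph{A refinement of sutured Floer homology}, J. Symplectic Geom. 13 (2015).

\bibitem[ALR23]{ALR23} M.~Aganagic, E.~LePage and M.~Rap\v c\'ak, \emph{Homological link invariants from Floer theory}, arXiv:2305.13480.

\bibitem[Aur10]{Aur10} D.~Auroux, \emph{Fukaya categories of symmetric products and bordered Heegaard--Floer homology}, J. G\"okova Geom. Topol. 4 (2010).

\bibitem[EP15]{EP15} A.~Efimov and L.~Positselski, \emph{Coherent analogues of matrix factorizations and relative singularity categories}, Algebra Number Theory 9 (2015).

\bibitem[GY22]{GY22} N.~Geer and M.~Young, \emph{Three dimensional topological quantum field theory from $U_q(\mathfrak{gl}(1|1))$ and $U(1|1)$ Chern--Simons theory}, arXiv:2210.04286.

\bibitem[Juh06]{Juh06} A.~Juh\'asz, \emph{Holomorphic discs and sutured manifolds}, Algebr. Geom. Topol. 6 (2006).

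\bibitem[Lip06]{Lip06} R.~Lipshitz, \emph{A cylindrical reformulation of Heegaard Floer homology}, Geom. Topol. 10 (2006).

\bibitem[LP20]{LP20} Y.~Lekili and A.~Polishchuk, \emph{Homological mirror symmetry for higher-dimensional pairs of pants}, Compos. Math. 156 (2020).

\bibitem[Man23a]{Man23a} A.~Manion, \emph{Surface gluing with signs and gradings in decategorified Heegaard Floer theory}, arXiv preprint, March 2023.

\bibitem[Man23b]{Man23b} A.~Manion, \emph{Decategorified Heegaard Floer theory and actions of both $E$ and $F$}, arXiv:2303.06462.

\bibitem[Mik15]{Mik15} V.~Mikhaylov, \emph{Analytic torsion, 3d mirror symmetry and supergroup Chern--Simons theories}, arXiv:1505.03130.

\bibitem[MOS09]{MOS09} C.~Manolescu, P.~Ozsv\'ath and S.~Sarkar, \emph{A combinatorial description of knot Floer homology}, Ann. of Math. 169 (2009).

\bibitem[MR20]{MR20} A.~Manion and R.~Rouquier, \emph{Higher representations and cornered Heegaard Floer homology}, arXiv:2009.09627.

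\bibitem[OS04]{OS04} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks and knot invariants}, Adv. Math. 186 (2004).

\bibitem[OS08]{OS08} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Holomorphic disks, link invariants and the multi-variable Alexander polynomial}, Algebr. Geom. Topol. 8 (2008).

\bibitem[OS19]{OS19} P.~Ozsv\'ath and Z.~Szab\'o, \emph{Algebras with matchings and knot Floer homology}, arXiv:1912.01657.

\bibitem[OS22]{OS22} P.~Ozsv\'ath and Z.~Szab\'o, \emph{The pong algebra}, arXiv preprint, 2022.

\bibitem[PV16]{PV16} I.~Petkova and V.~V\'ertesi, \emph{Combinatorial tangle Floer homology}, Geom. Topol. 20 (2016).

\bibitem[SZ26]{SZ26} V.~Shende and P.~Zhou, \emph{Topological algebra of symplectic geometry of symmetric powers}, arXiv:2604.01208.

\bibitem[Zem15]{Zem15} I.~Zemke, \emph{Graph cobordisms and Heegaard Floer homology}, arXiv:1512.01184.

\bibitem[Zem17]{Zem17} I.~Zemke, \emph{Quasistabilization and basepoint moving maps in link Floer homology}, Algebr. Geom. Topol. 17 (2017).

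\bibitem[Zib20]{Zib20} C.~Zibrowius, \emph{Peculiar modules for 4-ended tangles}, J. Topol. 13 (2020).

\end{thebibliography}

\end{document}
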